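\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[The Hardy--Littlewood--Sobolev inequality on submanifolds]{An existence theorem for the sharp Hardy--Littlewood--Sobolev inequality on closed submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A theorem of Lieb \cite{Lieb} determines the best constant in the conformally invariant Hardy--Littlewood--Sobolev inequality. The constant is the same on $\R^n$ and on the unit sphere $S^n$, and on $S^n$ it is attained by the constant functions. The inequality makes sense on any closed submanifold of Euclidean space. Let $n,m \geq 1$, let $0<\lambda<n$, and put $p = \frac{2n}{2n-\lambda}$. By a closed Lipschitz submanifold we mean a non-empty compact set $\Sigma \subset \R^{n+m}$ which is locally bi-Lipschitz homeomorphic to open subsets of $\R^n$. The best constant on $\Sigma$ is
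\[Y(\Sigma) = \sup \bigg\{ \int_\Sigma \int_\Sigma \frac{f(x) \, f(x')}{|x-x'|^\lambda} \, d\HH^n(x) \, d\HH^n(x') : \ f \geq 0, \ \|f\|_{L^p(\Sigma)} = 1 \bigg\}.\]
It is finite and invariant under M\"obius transformations. Two questions arise:
\begin{itemize}
\item[(a)] Is the supremum attained?
\item[(b)] Are the round spheres the only submanifolds which minimize $Y$?
\end{itemize}
A maximizer is a positive solution of
\begin{equation}
\label{euler.lagrange}
\int_\Sigma \frac{f(x')}{|x-x'|^\lambda} \, d\HH^n(x') = Y(\Sigma) \, f(x)^{\frac{\lambda}{2n-\lambda}}.
\end{equation}
On $S^n$, this is the equation of constant integral curvature studied by Zhu \cite{Zhu}. Thus, (a) is an extrinsic analogue of the Yamabe problem.

The obstacle in (a) is that maximizing sequences may concentrate. As in the work of Aubin \cite{Aubin} and Schoen \cite{Schoen}, concentration is excluded by a strict inequality.

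\begin{theorem}
\label{criterion}
Let $\Sigma$ be a closed $C^1$ submanifold with $Y(\Sigma) > Y(S^n)$. Then every maximizing sequence has a subsequence which converges in $L^p(\Sigma)$.
\end{theorem}

Theorem \ref{criterion} follows from the methods of Lieb \cite{Lieb} and Lions \cite{Lions}; a proof is included in the appendix. Criteria of this kind were obtained by Han and Zhu \cite{Han-Zhu} and by Zhang and Han \cite{Zhang-Han} for intrinsic kernels on closed manifolds, and by Hang, Wang, and Yan \cite{HWY} and Gluck and Zhu \cite{Gluck-Zhu} for extension operators. In all these problems, the main issue is to verify the strict inequality.

For $n=1$, the inequality $Y(\Sigma) > Y(S^1)$ holds for every closed curve other than a circle. This follows by taking $f$ constant and using known inequalities for means of chords (see \cite{Luko}, \cite{ACFGH}, \cite{EHL}). For $n \geq 2$, constant test functions do not suffice, as one sees by considering long thin tubes. We know of no earlier answer to (a) or (b) in this case, even for smooth surfaces in $\R^3$.

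Our main result answers both questions, for all $n$, $m$, and $\lambda$.

\begin{theorem}
\label{main.theorem}
Let $\Sigma \subset \R^{n+m}$ be a closed Lipschitz submanifold of dimension $n$ which is not a round sphere. Then $Y(\Sigma) > Y(S^n)$. Consequently, the supremum $Y(\Sigma)$ is attained on every closed $C^1$ submanifold.
\end{theorem}

We do not claim that maximizers exist when $\Sigma$ is merely Lipschitz. The proof of Theorem \ref{main.theorem} is quantitative, and it gives a uniform gap for submanifolds with non-trivial topology.

\begin{theorem}
\label{gap.theorem}
For every $\tau>0$, there is a constant $\eta = \eta(n,m,\lambda,\tau) > 0$ with the following property. If $\Sigma$ is a connected closed $C^1$ submanifold with $Y(\Sigma) < Y(S^n)+\eta$, then $\Sigma$ lies within Hausdorff distance $\tau \operatorname{diam} \Sigma$ of a round $n$-sphere, and some homeomorphism of $\R^{n+m}$ maps this sphere onto $\Sigma$.
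\end{theorem}

By duality, Theorem \ref{main.theorem} is a statement about trace inequalities. For traces on planes, the sharp constants were found by Einav and Loss \cite{Einav-Loss}.

\begin{corollary}
\label{trace}
Let $\frac{m}{2} < s < \frac{n+m}{2}$ and $q = \frac{2n}{n+m-2s}$. Among closed Lipschitz submanifolds of dimension $n$, the best constant in the inequality
\[\|U\|_{L^q(\Sigma)}^2 \leq C \int_{\R^{n+m}} |(-\Delta)^{\frac{s}{2}} U|^2\]
is minimized precisely by the round spheres. If $\Sigma$ is of class $C^1$, the best constant is attained in $\dot{H}^s(\R^{n+m})$.
\end{corollary}

When $s=m=1$ and $n \geq 2$, the extremal function satisfies $-\Delta U = c \, U^{\frac{n+1}{n-1}} \, \HH^n|_\Sigma$. This says, in a weak sense, that the metric $U^{\frac{4}{n-1}} \, |dx|^2$ is scalar flat away from $\Sigma$ and that the mean curvature has a constant jump across $\Sigma$. It is a two-sided version of a problem of Escobar \cite{Escobar}.

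Let us describe the proof of Theorem \ref{main.theorem}. A Lipschitz submanifold has no second fundamental form, so we cannot expand the energy of a test function in terms of curvature. Instead, we dilate $\Sigma$ about a point of differentiability and project it stereographically to $S^{n+m}$. The image lies in a thin neighborhood of an equatorial sphere $S^n$, although it need not be a graph. It therefore suffices to show that $S^n$ is a strict local minimum of $Y$, modulo M\"obius transformations, with respect to the Hausdorff distance and under a degree condition.

To that end, we identify a neighborhood of $S^n$ conformally with a subset of $S^n \times \mathbb{H}^m$, and take a test function which is constant in the product metric. Excess area increases the quotient, while displacement in the second factor decreases it. We show that the gain exceeds the loss. In the Yamabe problem, strict inequalities were derived from the sign of the full second variation at the model by Brendle \cite{Brendle} and by Brendle and Chen \cite{Brendle-Chen}. Here, the sign comes from the Fourier series argument of \cite{ACFGH}, \cite{EHL}, applied on great circles. To reach the second variation, we associate a $BV$ function to the submanifold and divide it by the square root of the excess. This device comes from the regularity theory of De Giorgi and Almgren (see \cite{DeLellis-Spadaro}).

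\section{Auxiliary results}

Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $n$, $m$, and $\lambda$. We write $d\omega$ for the standard measure on $S^n$, and we put
\[\kappa = \int_{S^n} |\omega-\omega'|^{-\lambda} \, d\omega'.\]
Since $\frac{2}{p} = 2-\frac{\lambda}{n}$, Lieb's theorem states that
\begin{equation}
\label{lieb}
Y(S^n) \, |S^n|^{2-\frac{\lambda}{n}} = \kappa \, |S^n|.
\end{equation}

Let $F$ be a M\"obius transformation or a stereographic projection, and let $\ell$ be its conformal factor. Then $|F(x)-F(x')|^2 = \ell(x) \, \ell(x') \, |x-x'|^2$. The substitution $f = \ell^{n-\frac{\lambda}{2}} \, \tilde{f} \circ F$ shows that $Y(F(\Sigma)) = Y(\Sigma)$. We will use the inverse stereographic projection $\sigma: \R^n \times \R^m \to S^{n+m}$, given by
\[\sigma(x) = \frac{(2x_1, \, 1-|x|^2, \, 2x_2)}{1+|x|^2}, \qquad x = (x_1,x_2).\]

For positive measures $\mu$ and $\nu$, let $I(\mu,\nu) = \iint |x-x'|^{-\lambda} \, d\mu \, d\nu$. The kernel is a positive superposition of Gaussians, and hence positive definite. Therefore,
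\begin{equation}
\label{cauchy.schwarz}
I(\mu,\nu)^2 \leq I(\mu,\mu) \, I(\nu,\nu).
\end{equation}

For $\theta \in (0,\pi)$, we denote by $\langle \cdot \rangle_\theta$ the average over all pairs $(\omega,\omega') \in S^n \times S^n$ at geodesic distance $\theta$. Equivalently, we average over the pairs $(\gamma(0),\gamma(\theta))$, where $\gamma$ runs through all unit speed great circles.

\begin{proposition}
\label{second.variation}
For every $v \in H^1(S^n)$, we have
\[\int_{S^n} \int_{S^n} \frac{|v(\omega)-v(\omega')|^2}{|\omega-\omega'|^{\lambda+2}} \, d\omega \, d\omega' \leq \frac{\kappa}{n} \int_{S^n} |\nabla v|^2.\]
If equality holds, then $v$ is the restriction of an affine function.
\end{proposition}

\textbf{Proof.}
On a great circle $\gamma$, write $v(\gamma(t)) = \sum_k c_k \, e^{ikt}$. For $0<\theta<\pi$, we have $|\sin \frac{k\theta}{2}| \leq |k| \sin \frac{\theta}{2}$, and the inequality is strict for $|k| \geq 2$. By Parseval's identity,
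\[\int_0^{2\pi} \frac{|v(\gamma(t+\theta))-v(\gamma(t))|^2}{4 \sin^2 \frac{\theta}{2}} \, dt \leq \int_0^{2\pi} |(v \circ \gamma)'(t)|^2 \, dt.\]
Averaging over $\gamma$ gives
\[\bigg\langle \frac{|v(\omega)-v(\omega')|^2}{|\omega-\omega'|^2} \bigg\rangle_\theta \leq \frac{1}{n \, |S^n|} \int_{S^n} |\nabla v|^2.\]
The measure $|\omega-\omega'|^{-\lambda} \, d\omega \, d\omega'$ has total mass $\kappa \, |S^n|$, so the inequality follows.

The difference of the two sides is a non-negative quadratic form which is invariant under $O(n+1)$. Hence, it is diagonal with respect to the decomposition into spherical harmonics, and it suffices to discuss equality for a non-zero harmonic $v$ of degree $l$. Equality forces $c_k = 0$ for $|k| \geq 2$ on every great circle. If $l$ is even, then $v$ is constant on every great circle, and $l=0$. If $l$ is odd, then $(v \circ \gamma)'' = -v \circ \gamma$ for all $\gamma$. This gives $\Delta v = -nv$, and $l=1$. \\

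The next lemma involves the function $\Phi(t) = \frac{t^2}{1+t}$, $t \geq 0$. This function is convex, increasing, and $1$-Lipschitz. It satisfies $\Phi(a+b) \leq a^2+b$, $\min\{1,t^2\} \leq 2\Phi(t)$, and $\Phi(At) \leq A^2 \, \Phi(t)$ for $A \geq 1$.

\begin{lemma}
\label{two.point}
Let $w \in BV(S^n)$. Suppose that $|Dw| \leq a \, d\omega + \nu$, where $0 \leq a \in L^2(S^n)$ and $\nu$ is a positive measure. Then
\[\Big\langle \Phi \Big( \frac{|w(\omega)-w(\omega')|}{\theta} \Big) \Big\rangle_\theta \leq \frac{1}{|S^n|} \, \bigg( \int_{S^n} a^2 + \nu(S^n) \bigg)\]
for all $\theta \in (0,\pi)$.
\end{lemma}

\textbf{Proof.}
We mollify $w$ by averaging over rotations close to the identity. This yields smooth functions $w_k \to w$ in $L^1$ with $|\nabla w_k| \leq a_k+b_k$, where $\|a_k\|_{L^2} \leq \|a\|_{L^2}$ and $\|b_k\|_{L^1} \leq \nu(S^n)$. By Jensen's inequality,
\[\Phi \Big( \frac{|w_k(\gamma(\theta))-w_k(\gamma(0))|}{\theta} \Big) \leq \frac{1}{\theta} \int_0^\theta (a_k^2+b_k)(\gamma(t)) \, dt.\]
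We now average over $\gamma$ and let $k \to \infty$.

\section{The main estimate}

We write the points of $S^{n+m}$ as $X = (y,z) \in \R^{n+1} \times \R^m$, and identify $S^n$ with the set $\{z=0\}$. For $|z|<1$, let
\[\rho = |y| = \sqrt{1-|z|^2}, \qquad \omega = P(X) = \frac{y}{|y|}.\]
The metric
\[\hat{g} = \rho^{-2} \, g_{S^{n+m}} = g_{S^n} + \rho^{-2} \, (d\rho^2+|dz|^2)\]
is a Riemannian product. In particular, the maps $P$ and $z$ are $1$-Lipschitz with respect to $\hat{g}$. Moreover,
\begin{equation}
\label{chord}
\frac{|X-X'|^2}{\rho \rho'} = |\omega-\omega'|^2 + D(z,z')^2, \qquad D(z,z')^2 = \frac{(\rho-\rho')^2+|z-z'|^2}{\rho\rho'}.
\end{equation}
If $|z|,|z'| \leq \delta \leq \frac{1}{2}$, then $D(z,z')^2 \leq (1+C\delta^2) \, |z-z'|^2$.

Let $0 < \delta \leq \frac{1}{2\sqrt{m}}$. A closed Lipschitz submanifold $M \subset S^{n+m}$ of dimension $n$ will be called \emph{$\delta$-admissible} if the following conditions hold:
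\begin{itemize}
\item We have $|z| \leq \delta$ on $M$.
\item The map $P: M \to S^n$ has degree $1$ modulo $2$. In particular, it is onto.
\end{itemize}
We say that $M$ is \emph{balanced} if
\[\int_M z \otimes (y-\bar{y}) \, d\HH^n = 0,\]
where $\bar{y}$ is the mean value of $y$ on $M$ with respect to $\HH^n$.

Suppose that $M$ is $\delta$-admissible. Let $\mu = \rho^{-n} \, \HH^n|_M$ be its volume measure with respect to $\hat{g}$. Gradients and Jacobians on $M$ will also be taken with respect to $\hat{g}$. We define the excess of $M$ by
\[E = \mu(M) - |S^n|.\]
Using the test function $f = \rho^{\frac{\lambda}{2}-n}$ and the identity (\ref{chord}), we obtain
\begin{equation}
\label{test}
\int_M \int_M K \, d\mu \, d\mu \leq Y(M) \, (|S^n|+E)^{2-\frac{\lambda}{n}},
\end{equation}
where $K(X,X') = (|\omega-\omega'|^2+D(z,z')^2)^{-\frac{\lambda}{2}}$.

Let $J$ be the Jacobian of $P: M \to S^n$, let $N(\omega)$ be the number of points of $M$ above $\omega$, and let $G = \{\omega \in S^n: N(\omega) = 1\}$. For $\omega \in G$, we denote by $X(\omega)$ the point of $M$ above $\omega$. We split $\mu$ as $\mu_0+\mu_1$, where $\mu_0$ is the restriction of $J\mu$ to $P^{-1}(G)$. Below we use the area and coarea formulas on rectifiable sets (see \cite{Federer}, Section 3.2).

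\begin{lemma}
\label{excess}
We have $P_* \mu_0 = 1_G \, d\omega$ and $\mu_1 \geq 0$. Moreover,
\[|S^n \setminus G| \leq E, \qquad \mu_1(M) = E+|S^n \setminus G|, \qquad \int_M |\nabla z|^2 \, d\mu_0 \leq 2E.\]
\end{lemma}

\textbf{Proof.}
Consider a point where $M$ has a tangent plane. Let $t_1,\hdots,t_n \in [0,1]$ be the eigenvalues of the form $\rho^{-2} \, (d\rho^2+|dz|^2)$ on this plane, relative to $\hat{g}$. Then $J^2 = \prod_i (1-t_i) \leq 1$ and $|\nabla z|^2 \leq \sum_i t_i$. If $J>0$, then $\sum_i t_i \leq -2 \log J \leq 2 \, (J^{-1}-1)$. In any case,
\[J \, |\nabla z|^2 \leq 2 \, (1-J).\]
The area formula gives $P_* \mu_0 = 1_G \, d\omega$ and
\[E = \int_M (1-J) \, d\mu + \int_{S^n} (N-1) \, d\omega.\]
Both integrands are non-negative, and $N-1 \geq 1$ outside $G$. This proves the two inequalities. Finally, $\mu_1(M) = |S^n|+E-|G|$. \\

In the next step, we extend the height function from $G$ to all of $S^n$.

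\begin{proposition}
\label{height}
There is a function $u = (u_1,\hdots,u_m) \in BV(S^n,\R^m)$ such that $|u_\alpha| \leq \delta$, $u(\omega) = z(X(\omega))$ for $\omega \in G$, and
\begin{equation}
\label{bv.bound}
|Du_\alpha| \leq a_\alpha \, d\omega + P_* \mu_1, \qquad \sum_{\alpha=1}^m \int_{S^n} a_\alpha^2 \leq 2E.
\end{equation}
\end{proposition}

\textbf{Proof.}
Fix $\alpha$. For $t \in (-\delta,\delta)$, let $\Omega_t = M \cap \{z_\alpha>t\}$ and $\Gamma_t = M \cap \{z_\alpha=t\}$. Let $A_t$ be the set of all $\omega \in S^n$ which have a finite and odd number of preimages in $\Omega_t$. We define
\[u_\alpha = -\delta + \int_{-\delta}^\delta 1_{A_t} \, dt.\]
Clearly, $|u_\alpha| \leq \delta$, and $u_\alpha(\omega) = z_\alpha(X(\omega))$ for $\omega \in G$.

Cover $M$ by finitely many bi-Lipschitz charts. By Rademacher's theorem and the area formula, almost every $\omega$ has finitely many preimages, at each of which $P$ is differentiable with invertible differential. If such a point $\omega$ lies outside $P(\Gamma_t)$, then $1_{A_t}(\omega)$ equals the degree modulo $2$ of $P|_{\Omega_t}$ at $\omega$. This degree is locally constant on the complement of the compact set $P(\Gamma_t)$.

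For almost every $t$, the set $\Gamma_t$ has finite $(n-1)$-dimensional measure. For such $t$, the set $A_t$ agrees up to a null set with an open set whose boundary lies in $P(\Gamma_t)$. An open set whose boundary has finite $\HH^{n-1}$ measure has finite perimeter, and its perimeter measure is bounded by $\HH^{n-1}$ restricted to the boundary (see \cite{AFP}, Section 3.5). Since $P$ is $1$-Lipschitz, we obtain
\[|D1_{A_t}| \leq \HH^{n-1}|_{P(\Gamma_t)} \leq P_* \big( \HH_{\hat{g}}^{n-1}|_{\Gamma_t} \big).\]
We integrate over $t$ and use the coarea formula. As $|\nabla z_\alpha| \leq 1$, this gives
\[|Du_\alpha| \leq P_* (|\nabla z_\alpha| \, \mu) \leq a_\alpha \, d\omega + P_* \mu_1,\]
where $a_\alpha(\omega) = |\nabla z_\alpha|(X(\omega))$ on $G$ and $a_\alpha = 0$ elsewhere. The bound for $a_\alpha$ follows from Lemma \ref{excess}. \\

\begin{corollary}
\label{oscillation}
For all $\theta \in (0,\pi)$, we have
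\begin{equation}
\label{modulus}
\Big\langle \Phi \Big( \frac{|u(\omega)-u(\omega')|}{\theta} \Big) \Big\rangle_\theta \leq CE, \qquad \big\langle |u(\omega)-u(\omega')|^2 \big\rangle_\theta \leq C \theta E.
\end{equation}
If $\bar{u}$ denotes the mean value of $u$, then
\begin{equation}
\label{poincare}
\int_{S^n} |u-\bar{u}|^2 \, d\omega + \int_M |z-\bar{u}|^2 \, d\mu \leq CE.
\end{equation}
In particular, if $E=0$, then $M$ is the round sphere $\{z=\bar{u}\}$.
\end{corollary}

\textbf{Proof.}
The first inequality in (\ref{modulus}) follows by applying Lemma \ref{two.point} to each component of $u$. It implies the second one, because $u$ is bounded and $t^2 = \theta \, (\theta+t) \, \Phi(t/\theta)$. Integration over $\theta$ gives the bound for the first term in (\ref{poincare}). The second term is at most $\int_G |u-\bar{u}|^2 + C \mu_1(M)$. If $E=0$, then $z=\bar{u}$ on $M$ by continuity, and the last statement holds since $P$ is onto. \\

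\begin{proposition}
\label{main.estimate}
There are positive constants $\delta_0$ and $c_0$, depending only on $n$, $m$, and $\lambda$, such that
\[Y(M) \geq Y(S^n) + c_0 \min\{E,1\}\]
whenever $M$ is $\delta_0$-admissible and balanced.
\end{proposition}

\textbf{Proof.}
If not, there are numbers $\delta_j \to 0$ and balanced, $\delta_j$-admissible submanifolds $M_j$ such that
\begin{equation}
\label{contradiction}
Y(M_j) < Y(S^n) + \frac{1}{j} \min\{E_j,1\}.
\end{equation}
Corollary \ref{oscillation} implies $E_j>0$. We pass to subsequences when needed, and we usually omit the index $j$.

\textit{Step 1: The excess tends to $0$.} Since $K \geq c$, the inequality (\ref{test}) shows that $\mu(M)$ is bounded. Thus, $\mu$ converges weakly to a measure $\nu$ on $S^n$ with total mass $V = |S^n| + \lim E$. By (\ref{test}) and lower semicontinuity, $I(\nu,\nu) \leq Y(S^n) \, V^{2-\frac{\lambda}{n}}$. On the other hand, (\ref{cauchy.schwarz}) gives
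\[(\kappa V)^2 = I(\nu,d\omega)^2 \leq \kappa \, |S^n| \, I(\nu,\nu).\]
In view of (\ref{lieb}), these inequalities imply $V \leq |S^n|$. Hence, $E \to 0$.

\textit{Step 2: The rescaled height functions converge.} Let $v_j = E^{-\frac{1}{2}} \, (u-\bar{u})$. By (\ref{poincare}), this sequence is bounded in $L^2$. Let $\mathcal{A}_t$ be the operator which averages a function over geodesic balls of radius $t$. By (\ref{modulus}), we have $\|v_j-\mathcal{A}_t v_j\|_{L^2}^2 \leq Ct$. Since each $\mathcal{A}_t$ is compact, we may assume that $v_j \to v$ strongly in $L^2$.

We next divide (\ref{bv.bound}) by $E^{\frac{1}{2}}$. The measures $E^{-\frac{1}{2}} \, P_* \mu_1$ have mass at most $2E^{\frac{1}{2}}$, which tends to $0$. The functions $E^{-\frac{1}{2}} \, a_\alpha$ converge weakly in $L^2$ to functions $b_\alpha$ with $\sum_\alpha \int b_\alpha^2 \leq 2$. In the limit, $|Dv_\alpha| \leq b_\alpha \, d\omega$. Therefore, $v \in H^1$ and
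\begin{equation}
\label{energy.bound}
\int_{S^n} |\nabla v|^2 \leq 2.
\end{equation}
Clearly, $v$ has mean value $0$. Since $M$ is balanced,
\[0 = \int_M (z-\bar{u}) \otimes (y-\bar{y}) \, \rho^n \, d\mu = E^{\frac{1}{2}} \int_G v_j \otimes (\rho \, \omega-\bar{y}) \, \rho^n \, d\omega + O(E).\]
Here $\rho \to 1$ uniformly, $\bar{y}$ is bounded, and $|S^n \setminus G| \to 0$. It follows that
\begin{equation}
\label{orthogonality}
\int_{S^n} v = 0, \qquad \int_{S^n} v \otimes \omega = 0.
\end{equation}

\textit{Step 3: The gain.} Let $r = |\omega-\omega'|$, and define
\[L = \int_G \int_G r^{-\lambda} \, \bigg[ 1 - \Big( 1+\frac{D(u(\omega),u(\omega'))^2}{r^2} \Big)^{-\frac{\lambda}{2}} \bigg] \, d\omega \, d\omega'.\]
Then
\[\iint K \, d\mu_0 \, d\mu_0 = \int_G \int_G r^{-\lambda} \, d\omega \, d\omega' - L \geq \kappa \, |S^n| - 2\kappa \, |S^n \setminus G| - L.\]
Uniformly for $X \in M$, we have
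\[\int K(X,\cdot) \, d\mu_0 \geq \int_{S^n} (r^2+C\delta^2)^{-\frac{\lambda}{2}} \, d\omega' - \int_{S^n \setminus G} r^{-\lambda} \, d\omega' = \kappa-o(1).\]
By Lemma \ref{excess}, this implies
\[2 \iint K \, d\mu_0 \, d\mu_1 \geq 2\kappa E + 2\kappa \, |S^n \setminus G| - o(E).\]
Adding the two estimates, we obtain
\[\iint K \, d\mu \, d\mu \geq \kappa \, |S^n| + 2\kappa E - L - o(E).\]
By (\ref{lieb}), (\ref{test}), and (\ref{contradiction}), the left hand side is at most $\kappa \, |S^n| + (2-\frac{\lambda}{n}) \, \kappa E + o(E)$. Consequently,
\begin{equation}
\label{lower.bound}
\liminf_{j \to \infty} \frac{L}{E} \geq \frac{\lambda\kappa}{n}.
\end{equation}

\textit{Step 4: The loss.} The expression in square brackets is at most $\min\{1,\frac{\lambda}{2} \, D^2/r^2\}$. Let $\theta$ be the geodesic distance from $\omega$ to $\omega'$, and fix $t>0$. On the set $\{\theta \leq t\}$, we bound the bracket by $C \, \Phi(|u(\omega)-u(\omega')|/\theta)$. By (\ref{modulus}), the contribution of this set to $L$ is at most
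\[CE \int_0^t \theta^{n-1-\lambda} \, d\theta \leq CE \, t^{n-\lambda}.\]
The contribution of the set $\{\theta>t\}$ is at most
\[\frac{\lambda}{2} \, (1+C\delta^2) \, E \iint_{\{\theta>t\}} \frac{|v_j(\omega)-v_j(\omega')|^2}{r^{\lambda+2}} \, d\omega \, d\omega'.\]
We let $j \to \infty$, using the strong convergence of $v_j$, and then let $t \to 0$. Combining the result with (\ref{lower.bound}), Proposition \ref{second.variation}, and (\ref{energy.bound}), we find
\[\frac{\lambda\kappa}{n} \leq \frac{\lambda}{2} \iint \frac{|v(\omega)-v(\omega')|^2}{r^{\lambda+2}} \, d\omega \, d\omega' \leq \frac{\lambda\kappa}{2n} \int_{S^n} |\nabla v|^2 \leq \frac{\lambda\kappa}{n}.\]
Equality holds throughout. Hence $v \neq 0$, and each component of $v$ is affine. This contradicts (\ref{orthogonality}).

\section{Proof of the main result}

We first show that a small rotation makes an admissible submanifold balanced.

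\begin{lemma}
\label{balancing}
There is a constant $\delta_1 = \delta_1(n,m,\lambda)>0$ with the following property. If $M$ is $\delta_1$-admissible and $Y(M) \leq 2 \, Y(S^n)$, then there is a rotation $O$ of $S^{n+m}$ such that $O(M)$ is $\delta_0$-admissible and balanced.
\end{lemma}

\textbf{Proof.}
Constant test functions give $Y(M) \geq 2^{-\lambda} \, \HH^n(M)^{\frac{\lambda}{n}}$, so $\HH^n(M) \leq C$. Let $\bar{X}$ be the center of mass of $M$, and consider the symmetric matrix
\[B = \int_M (X-\bar{X}) \otimes (X-\bar{X}) \, d\HH^n.\]
All entries of $B$ which involve $z$ are $O(\delta_1)$. Since $P$ is onto and $1$-Lipschitz, every unit vector $e \in \R^{n+1} \times \{0\}$ satisfies
\[\langle Be,e \rangle \geq \int_{S^n} \langle \omega-\bar{y},e \rangle^2 \, d\omega - C\delta_1 \geq \frac{|S^n|}{n+1} - C\delta_1.\]
Hence, for $\delta_1$ small, the eigenvectors belonging to the $n+1$ largest eigenvalues of $B$ span a subspace at distance $O(\delta_1)$ from $\R^{n+1} \times \{0\}$. Choose a rotation $O$ with $|O-\mathrm{id}| \leq C\delta_1$ which maps this subspace to $\R^{n+1} \times \{0\}$. The matrix associated with $O(M)$ is block diagonal, so $O(M)$ is balanced. Moreover, $|z| \leq C\delta_1$ on $O(M)$. Finally, the maps $P \circ O$ and $P$ are uniformly close on $M$, and therefore have the same degree. \\

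\begin{lemma}
\label{dilation}
Let $\Sigma$ be a closed Lipschitz submanifold. Let $\varphi$ be a bi-Lipschitz map from the ball $B_{2R}(0) \subset \R^n$ onto an open subset of $\Sigma$ such that $\varphi(\xi) = (\xi,0)+o(|\xi|)$ as $\xi \to 0$. Then $\sigma(\varepsilon^{-1} \Sigma)$ converges to $S^n$ in the Hausdorff distance as $\varepsilon \to 0$. Moreover, for any given $\delta$, it is $\delta$-admissible if $\varepsilon$ is sufficiently small.
\end{lemma}

\textbf{Proof.}
We define a continuous map $\Theta_\varepsilon: \Sigma \to S^n$ by
\[\Theta_\varepsilon(\varphi(\xi)) = \sigma \Big( \frac{(\xi,0)}{\varepsilon \, (1-|\xi|/R)} \Big)\]
for $|\xi|<R$, and by $\Theta_\varepsilon = \sigma(\infty)$ outside $\varphi(B_R(0))$. It maps $\varphi(B_R(0))$ homeomorphically onto $S^n \setminus \{\sigma(\infty)\}$. Thus, it has degree $1$ modulo $2$.

It suffices to show that $|\sigma(x/\varepsilon)-\Theta_\varepsilon(x)| \to 0$ uniformly on $\Sigma$. Note that $|\sigma(a)-\sigma(b)| \leq 2 \, |a-b|/|b|$. Hence, on $\varphi(B_t(0))$ the difference tends to $0$ as $t \to 0$, uniformly in $\varepsilon$. For fixed $t$, both maps converge to $\sigma(\infty)$ uniformly outside $\varphi(B_t(0))$ as $\varepsilon \to 0$. This proves the lemma. \\

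\textbf{Proof of Theorem \ref{main.theorem}.}
Suppose that $Y(\Sigma) \leq Y(S^n)$. A bi-Lipschitz chart of $\Sigma$ is differentiable at some point, and its differential there is injective. After a rigid motion of $\Sigma$ and an affine change of coordinates, Lemma \ref{dilation} applies. By Lemma \ref{balancing}, some M\"obius image $M$ of $\Sigma$ is $\delta_0$-admissible and balanced. Since $Y(M) = Y(\Sigma)$, Proposition \ref{main.estimate} gives $E=0$. By Corollary \ref{oscillation}, $M$ is a round sphere, and so is $\Sigma$.

The existence statement follows from Theorem \ref{criterion} if $\Sigma$ is not a round sphere, and from Lieb's theorem otherwise. \\

\textbf{Proof of Corollary \ref{trace}.}
Let $\lambda = n+m-2s$, so that $q$ is the exponent dual to $p$. The operator $(-\Delta)^{-s}$ has kernel $c_s \, |x-x'|^{-\lambda}$ for some $c_s>0$. Hence, the measure $\nu = f \, \HH^n|_\Sigma$ satisfies $\|\nu\|_{\dot{H}^{-s}}^2 = c_s \, I(\nu,\nu)$. By duality, the best constant equals $c_s \, Y(\Sigma)$. If $f$ is a maximizer, then $U = (-\Delta)^{-s} \nu$ attains this constant. \\

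In the remainder of this section, we prove Theorem \ref{gap.theorem}. We need the following form of Reifenberg's theorem (see \cite{David-Toro}, Chapter 12).

\begin{theorem}[E.R.~Reifenberg; G.~David and T.~Toro \cite{David-Toro}]
\label{reifenberg}
There is a constant $\varepsilon_0 = \varepsilon_0(n,m)>0$ with the following property. Let $A \subset \R^{n+m}$ be a compact set within Hausdorff distance $\varepsilon_0$ of a round $n$-sphere $S$ of radius at least $\varepsilon_0^{-1}$. Suppose that, for all $x \in A$ and $0<t \leq \varepsilon_0^{-1}$, there is an $n$-plane $\Pi$ through $x$ such that $A \cap B_t(x)$ lies within distance $\varepsilon_0 t$ of $\Pi$, and $\Pi \cap B_t(x)$ lies within distance $\varepsilon_0 t$ of $A$. Then some homeomorphism of $\R^{n+m}$ maps $S$ onto $A$.
\end{theorem}

\textbf{Proof of Theorem \ref{gap.theorem}.}
We may assume that $\operatorname{diam} \Sigma = 2$. For $x \in \Sigma$ and $0<r \leq 1$, let $M_{x,r} = \sigma(r^{-1} (\Sigma-x))$. This set contains $\sigma(0)$ and has diameter at least $\sqrt{2}$. Let $\beta(x,r)$ be the infimum of the Hausdorff distances from $M_{x,r}$ to round $n$-spheres in $S^{n+m}$. The function $\beta$ is continuous. Since $\Sigma$ is compact and of class $C^1$, the proof of Lemma \ref{dilation} shows that $\beta(x,r) \to 0$ as $r \to 0$, uniformly in $x$.

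Fix a small number $\delta>0$. We claim that $\beta<\delta$ everywhere if $\eta$ is small enough, depending on $n$, $m$, $\lambda$, and $\delta$. Otherwise, there are $x_0$ and $r_0$ such that $\beta(x_0,r_0) = \delta$, while $\beta(x,r) \leq \delta$ for all $x \in \Sigma$ and $r \leq r_0$.

For each such pair $(x,r)$, choose a sphere $S$ at Hausdorff distance less than $2\delta$ from $M_{x,r}$. Its diameter is at least $1$. Consider the degree modulo $2$ of the nearest point projection $M_{x,r} \to S$. The projection between two nearby spheres is a homotopy equivalence. Hence, this degree does not depend on $S$ and is locally constant in $r$. By Lemma \ref{dilation}, it equals $1$. In particular, the projection is onto. It is $C$-Lipschitz and moves points by at most $2\delta$. Applying this near $\sigma(0)$, we obtain
\begin{equation}
\label{density}
\HH^n(\Sigma \cap B_r(x)) \geq c \, r^n \qquad \text{for all $x \in \Sigma$ and $r \leq r_0$.}
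\end{equation}

Let $M_0 = M_{x_0,r_0}$. The round $n$-spheres of diameter at least $1$ form a compact family, so each of them is mapped to $S^n$ by a $C$-bi-Lipschitz M\"obius transformation. By Lemma \ref{balancing}, there is a $C$-bi-Lipschitz M\"obius transformation $\Psi$ such that $\Psi(M_0)$ is $\delta_0$-admissible and balanced. If $\eta<c_0$, then its excess satisfies $E \leq \eta/c_0$ by Proposition \ref{main.estimate}. Consider the round sphere $S' = \Psi^{-1}(\{z=\bar{u}\})$. For $\eta$ small, it has the following properties:
\begin{itemize}
\item Every point of $S'$ is within distance $\frac{\delta}{4}$ of $M_0$. This follows from (\ref{poincare}) and the inequality $|S^n \setminus G| \leq E$.
\item Every point $X \in M_0$ with $|X-\sigma(\infty)| \geq \frac{\delta}{4}$ is within distance $\frac{\delta}{4}$ of $S'$. Indeed, (\ref{density}) bounds $\HH^n(M_0 \cap B_{\delta/8}(X))$ from below by a positive constant depending only on $n$, $m$, and $\delta$, whereas (\ref{poincare}) gives $\int_{M_0} \operatorname{dist}(\cdot,S')^2 \, d\HH^n \leq CE$.
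\end{itemize}
If $M_0$ meets the ball $B_{\delta/4}(\sigma(\infty))$, then it meets the boundary of this ball, since $M_0$ is connected. In that case, the whole ball lies within distance $\frac{3\delta}{4}$ of $S'$. We conclude that $\beta(x_0,r_0) \leq \frac{3\delta}{4}$. This contradiction proves the claim.

Taking $r=1$ in the claim, we see that $\Sigma$ is within Hausdorff distance $C\delta$ of a round sphere of radius $1+O(\delta)$. For each $x \in \Sigma$ and $r \leq 1$, the claim provides an $n$-plane or an $n$-sphere of radius at least $cr$ which approximates $\Sigma$ in $B_r(x)$, in the two-sided sense, up to an error $C\delta r$. In the ball of radius $t = \delta^{\frac{1}{2}} \, r$, such a sphere differs from a plane by at most $Ct^2/r$. Thus, for all $t \leq \delta^{\frac{1}{2}}$, a plane through $x$ approximates $\Sigma$ in $B_t(x)$ up to an error $C\delta^{\frac{1}{2}} \, t$. If $\delta$ is small enough, then $C\delta \leq \tau$, and Theorem \ref{reifenberg} applies to $\delta^{-\frac{3}{4}} \, \Sigma$. This completes the proof.

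\appendix

\section{Compactness of maximizing sequences}

In this section, we prove Theorem \ref{criterion}. Let $\Sigma$ be a closed $C^1$ submanifold, and let $q = \frac{2n}{\lambda}$ be the exponent dual to $p$. We denote the left hand side of (\ref{euler.lagrange}) by $Tf$, and we put $Q(f) = \int_\Sigma f \, Tf$. It follows from (\ref{cauchy.schwarz}) that $\|Tf\|_q \leq Y(\Sigma) \, \|f\|_p$.

\begin{lemma}
\label{weakly.null}
If $g_j \to 0$ weakly in $L^p(\Sigma)$, then
\[\limsup_{j \to \infty} Q(g_j) \leq Y(S^n) \, \limsup_{j \to \infty} \|g_j\|_p^2.\]
\end{lemma}

\textbf{Proof.}
Fix $\varepsilon>0$. Since $\Sigma$ is of class $C^1$, it is covered by finitely many charts whose bi-Lipschitz constants are as close to $1$ as we wish. By Lieb's theorem, we can arrange that $Q(g) \leq (Y(S^n)+\varepsilon) \, \|g\|_p^2$ whenever $g$ is supported in one chart. Choose continuous functions $\chi_i$, supported in these charts, with $\sum_i \chi_i^2 = 1$. As $p<2$, the reverse Minkowski inequality in $L^{\frac{p}{2}}$ gives $\sum_i \|\chi_i g_j\|_p^2 \leq \|g_j\|_p^2$. Hence,
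\[\sum_i Q(\chi_i g_j) \leq (Y(S^n)+\varepsilon) \, \|g_j\|_p^2.\]
The form $Q(g) - \sum_i Q(\chi_i g)$ has kernel $e(x,x') \, |x-x'|^{-\lambda}$, where $e$ is continuous and vanishes on the diagonal. Write $e = e_1+e_2$, where $|e_1| \leq \varepsilon$, and $e_2$ is continuous and vanishes near the diagonal. For $g=g_j$, the first part contributes at most $\varepsilon \, Y(\Sigma) \, \|g_j\|_p^2$. The second part has a continuous kernel, so its contribution tends to $0$. Since $\varepsilon$ is arbitrary, the lemma is proved. \\

\textbf{Proof of Theorem \ref{criterion}.}
Suppose that $f_j \geq 0$, $\|f_j\|_p = 1$, and $Q(f_j) \to Y(\Sigma)$. We may assume that $f_j \to f$ weakly in $L^p$. Note that $\|Tf_j\|_q \to Y(\Sigma)$. The functions $h_j = (Tf_j/\|Tf_j\|_q)^{q-1}$ have norm $1$ in $L^p$, and
\[\int_\Sigma (f_j+h_j) \, Tf_j = Q(f_j) + \|Tf_j\|_q \to 2 \, Y(\Sigma).\]
Thus, $\|f_j+h_j\|_p \to 2$. By uniform convexity, $\|f_j-h_j\|_p \to 0$. Truncating the kernel shows that $T: L^p \to L^1$ is compact. After passing to a subsequence, $Tf_j$ converges almost everywhere. Therefore, $f_j \to f$ almost everywhere.

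Let $t = \|f\|_p^p$. By the Brezis--Lieb lemma \cite{Brezis-Lieb}, $\|f_j-f\|_p^p \to 1-t$. Weak convergence gives $Q(f_j) = Q(f)+Q(f_j-f)+o(1)$. Using Lemma \ref{weakly.null}, we obtain
\[Y(\Sigma) \leq Y(\Sigma) \, t^{\frac{2}{p}} + Y(S^n) \, (1-t)^{\frac{2}{p}} \leq Y(\Sigma) \, t + Y(S^n) \, (1-t).\]
Since $Y(\Sigma)>Y(S^n)$, we have $t=1$. Hence, $f_j \to f$ in $L^p(\Sigma)$.

\end{document}
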